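# POISSON LEVEL STATISTICS AT FIXED ENERGY IN THE KAC–LUTTINGER MODEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet Laplacian in the unbounded component of the complement of a Poisson cloud of balls in $\mathbb R^d$, $d\ge2$. We prove that its eigenvalues in an interval at the bottom of the spectrum are almost surely simple. Around almost every energy of this interval, the levels in a large box, magnified by the volume, converge to a Poisson process. This also yields the limit distribution of the gaps, in a single sample, among a number of levels proportional to the volume. No Minami estimate is used. Degeneracies are excluded by an analytic continuation that merges two nearly coincident obstacles.

## 0 Introduction

The subject of this article is the spacing of energy levels in the Kac–Luttinger model [10], that is, for the Dirichlet Laplacian outside a Poisson cloud of balls in $\mathbb R^d$, $d\ge2$. Sznitman [18] bounded from below the gap between the first two levels in a large box, and pointed out how little is known about eigenvalue statistics among Poissonian obstacles. Those two levels come from the rarest clearings of the box, and their energy tends to $0$. Here we keep the energy fixed. The number of levels below it is then proportional to the volume, and every local arrangement of obstacles plays a part.

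Let us state the results. We take the radius of the obstacles as unit of length. Under $\mathbb P$, $\omega$ is a Poisson point process of intensity $\nu>0$, and $O_\omega$ is the complement of the closed unit balls centered at its points. We assume only that $O_\omega$ percolates, which is the case for small $\nu$. Its unbounded component $\mathcal C$ is then unique, see Chapter 4 of [13]. We call the bounded components *cavities*. They are sealed off from the rest of the medium, and we discard them.

For integer $\ell$, let $B_\ell=(-\ell,\ell)^d$. We write $\lambda^*_1\le\lambda^*_2\le\dots$ for the Dirichlet eigenvalues of $-\frac12\Delta$, with multiplicity, in $B_\ell\cap O_\omega$ with the cavities contained in $B_\ell$ removed. Let $H_{\mathcal C}$ be $-\frac12\Delta$ in $\mathcal C$ with Dirichlet conditions. Its density of states is
$$m(A)=\mathbb E\big[\operatorname{tr}\big(1_{[0,1)^d}\,1_A(H_{\mathcal C})\big)\big].\tag{0.1}$$

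We show that there is $E_0=E_0(d,\nu)>0$ such that the following holds with $I=(0,E_0)$. First, by Theorem 5.1,
$$\text{a.s., all eigenvalues of }H_{\mathcal C}\text{ in }I\text{ are simple, and }m\text{ has a density }n\text{ on }I.\tag{0.2}$$
Our main result is Theorem 6.1. It states that for almost every $E\in I$, as $\ell\to\infty$,
$$\sum_i\delta_{|B_\ell|(\lambda_i^*-E)}\ \text{ converges in law to a Poisson process on }\mathbb R\text{ of intensity }n(E).\tag{0.3}$$
Every subinterval of $I$ has positive $m$-measure, and the limit is non-trivial for $m$-a.e. $E\in I$. For the gaps, Corollary 6.3 shows that for compact intervals $J\subset I$ and $u>0$, in probability,
$$\frac1{|B_\ell|}\,\#\Big\{i:\ \lambda_i^*,\lambda^*_{i+1}\in J,\ \lambda^*_{i+1}-\lambda^*_i>\frac u{|B_\ell|}\Big\}\longrightarrow\int_J n(E)\,e^{-u\,n(E)}\,dE.\tag{0.4}$$
These statements hold more generally in every *localization interval*, as defined in Section 3.

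Poisson statistics at fixed energy go back to Molchanov [15] in one dimension, and to Minami [14] for the lattice Anderson model. See [6], [12] for level spacings, and [16], [11] for simplicity. Minami's estimate relies on random perturbations of rank one. For perturbations of higher rank, [9] obtains compound Poisson limits. In the continuum with $d\ge2$, the closest work is that of Dietlein and Elgart [2]. They treat alloy-type potentials near the bottom of the spectrum, by varying coupling constants that have a regular density. See also [8] for Bernoulli potentials in one dimension.

A Poisson cloud has no coupling constants. Moving an obstacle is not a monotone perturbation, and adding one is neither small nor of finite rank. For bounded Poisson potentials, localization was proved in [5]. To our knowledge, there is no published result on level statistics at fixed energy for a Poisson model with $d\ge2$.

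The heart of the proof is (0.2). The classical route to generic simplicity [19], [7] uses a rich family of small perturbations of a discrete spectrum. Here only translations of the balls are available, and the spectrum is dense. We use *twins*, that is, pairs of obstacles centered at $x\pm te$ with $t$ small. The boundary of their union depends analytically on $t$, up to and including $t=0$, where the two balls merge.

Suppose that multiple eigenvalues occur with positive probability. We hold the energy fixed, and compensate a change of $t$ by the motion of a third obstacle. The degeneracy then persists along an analytic curve. Since $\mathcal C$ contains arbitrarily close twins, we can arrange that this curve reaches $t=0$. There, first order perturbation theory produces a non-zero analytic function $h$ on the sphere with $h(-z)^2=-h(z)^2$. No such function exists.

To pass from (0.2) to (0.3), we show that the eigenvalues having a close neighbor, in both space and energy, carry a small part of the density of states. Lebesgue's differentiation theorem then replaces Minami's estimate.

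The article is organized as follows. Section 1 fixes notation. Sections 2 and 3 are preparatory. They provide the localization that we need, by combining the dilation of the cloud from [18] with the multiscale scheme of [4], [3]. We give the proofs because [5] does not cover hard obstacles. Section 4 studies the motion of one obstacle. Section 5 proves (0.2), and Section 6 proves (0.3) and (0.4).

Positive constants $c$ may change from line to line. They depend on $d$, on $\nu$, and on an upper bound for the energies.

## 1 Notation and preliminary facts

We gather here the notation and the standard facts used later. We write $B(x,r)$ for closed Euclidean balls and $Q(x,r)$ for open balls in the supremum norm $|\cdot|_\infty$. The $L^2$-norm is $\|\cdot\|$, and $\|u\|_x=\|u\|_{L^2(Q(x,1))}$ for $x\in\mathbb Z^d$. Functions are extended by $0$.

For $U$ open, $U_\omega=U\cap O_\omega$, and $H_U$ is $-\frac12\Delta$ in $U_\omega$ with Dirichlet conditions. The operator $H=H_{\mathbb R^d}$ is the direct sum of $H_{\mathcal C}$ and the operators of the cavities. We fix a bounded open interval $I\subset(0,\infty)$ and set $E_+=\sup I+1$. Comparison with the free Laplacian and with the free heat kernel gives
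$$H_U\text{ has at most }c(r^2E)^{d/2}\text{ eigenvalues in }[0,E],\text{ if }U\text{ lies in a cube of side }r,\tag{1.1}$$
$$\operatorname{tr}\big(1_A1_{[0,E_+]}(H_U)\big)\le c|A|,\quad\text{for all open }U\text{ and Borel }A.\tag{1.2}$$

Let $\mathcal D$ be the family of products of $d$ intervals, each equal to $\mathbb R$ or to an open half-line with integer endpoint. These sets describe a large box locally. Let $D\in\mathcal D$, let $Q$ be an open cube, and let $E\in I$. A real function $u$ is an *$E$-solution for $D$ in $Q$* if $\theta u\in H^1_0(D_\omega)$ for all $\theta\in C_c^\infty(Q)$, and $-\frac12\Delta u=Eu$ in $(D\cap Q)_\omega$. For Lipschitz $\eta$ with compact support in $Q$, testing against $\eta^2u$ gives
$$\tfrac12\|\nabla(\eta u)\|^2=E\|\eta u\|^2+\tfrac12\|u\nabla\eta\|^2.\tag{1.3}$$

For integer $j\ge1$, let $\theta_{x,j}$ be a smooth cutoff equal to $1$ on $Q(x,j+\frac13)$, supported in $Q(x,j+\frac23)$, with first and second derivatives bounded by $c$. Suppose that $Q\supseteq Q(x,j+2)$, and that $K$ is open with $D\cap Q(x,j+1)\subseteq K\subseteq D$. Then $\theta_{x,j}u$ is in the domain of $H_K$. Bounding $\nabla u$ by (1.3), we get
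$$\|(H_K-E)\,\theta_{x,j}u\|\le cj^d\max_{|y-x|_\infty=j}\|u\|_y.\tag{1.4}$$

We often use the Mecke formula in the following form. A property holds a.s. for all $k$-tuples of distinct points of $\omega$ if and only if, for a.e. $(x_1,\dots,x_k)$, it holds a.s. for the tuple $(x_1,\dots,x_k)$ in $\omega+\sum\delta_{x_i}$. Some events below involve quantifiers over parameters or functions. They belong to the $\sigma$-algebra generated by the Suslin sets, so Fubini's theorem applies to them after completion.

A configuration is in *general position* if, whenever a point $z$ lies on several spheres $\partial B(x_i,1)$, the vectors $z-x_i$ are linearly independent. By Sard's theorem, this holds a.s.

Finally, by the Harris inequality, any given ball lies in $\mathcal C$ with positive probability. By ergodicity, $\mathcal C$ contains arbitrarily large balls. Hence $H_{\mathcal C}$ has spectrum $[0,\infty)$, and $m$ charges every open subinterval of $(0,\infty)$.

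## 2 Dilations and resonances

This section bounds the probability that a box has an eigenvalue near a given energy. The mechanism is the expansion of the cloud from Section 6 of [18], applied to all eigenvalues at once.

**Lemma 2.1.** *Let $L\ge1$, let $K$ be a box with sides at most $4L$, and let $K_v$ be its image under the homothety of ratio $e^v$ with a given center. For $0\le E\le E_+$ and $0<\varepsilon\le1$,*
$$\int_0^1\mathbb P\big[\operatorname{dist}(E,\sigma(H_{K_v}))\le\varepsilon\big]\,dv\le cL^{2d}\varepsilon.\tag{2.1}$$

*Proof.* Take the center to be $0$. Let $M_\nu(E,v)$ be the expected number of eigenvalues of $H_{K_v}$ in $[0,E]$ at intensity $\nu$. For $0\le s\le1$ we have $e^s(U_\omega)\subseteq(e^sU)_{e^s\omega}$, and $e^s\omega$ has intensity $e^{-ds}\nu$. Therefore
$$M_\nu(e^{2s}E,v)\le M_{e^{-ds}\nu}(E,v+s)\le M_\nu(E,v+s)+c\,s\,E^{d/2}L^{2d}.$$
For the second inequality, couple the two intensities by thinning. The two clouds differ near $K_{v+s}$ with probability at most $csL^d$, and (1.1) applies on that event. Integrating in $v$ and using (1.1) again,
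$$\int_0^1\big(M_\nu(e^{2s}E,v)-M_\nu(E,v)\big)dv\le\int_1^{1+s}M_\nu(E,v)\,dv+csE^{d/2}L^{2d}\le csE^{d/2}L^{2d}.$$
If $E\ge4\varepsilon$, apply this at the energy $E'=E-2\varepsilon$, with $e^{2s}E'=E+\varepsilon$. Then $s\le3\varepsilon/(2E')\le1$, and (2.1) follows since $d\ge2$. If $E<4\varepsilon$, use (1.1) at the energy $5\varepsilon$. ∎

Let $x\in\mathbb Z^d$ and let $L\ge6$ be an integer. For $D\in\mathcal D$ and $1\le j\le L$, consider $K=D\cap Q(x,j+1)$, when it is not empty. As center of homothety, take the point whose $i$-th coordinate is the endpoint of the $i$-th factor of $D$ if that endpoint lies in $[x_i-j-1,x_i+j+1]$, and is $x_i$ otherwise. For $0\le v\le1/(8L)$ we then have $K\subseteq K_v\subseteq D\cap Q(x,j+2)$.

Let $\Sigma_{x,L}(v)$ be the set of eigenvalues in $[0,E_+]$ of all these operators $H_{K_v}$. There are at most $cL^{d+1}$ operators. So $\Sigma_{x,L}(v)$ has at most $cL^{2d+1}$ elements, and it depends only on $\omega$ in $Q(x,L+3)$.

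Average (2.1) over $v\in[0,1/(8L)]$, and use independence for the second bound below. For $0\le E\le E_+$, $\varepsilon\le1$ and $|x-y|_\infty>3L$, we find deterministic values $v,v'$ such that
$$\mathbb P[\operatorname{dist}(E,\Sigma_{x,L}(v))\le\varepsilon]\le cL^{4d}\varepsilon,\tag{2.2}$$
$$\mathbb P[\operatorname{dist}(\Sigma_{x,L}(0),\Sigma_{y,L}(v'))\le\varepsilon]\le cL^{7d}\varepsilon.\tag{2.3}$$
Moreover, by (1.4), every $E$-solution $u$ in $Q(x,j+2)$, $j\le L$, satisfies for each $v$
$$\big(1\wedge\operatorname{dist}(E,\Sigma_{x,L}(v))\big)\,\|u\|_{L^2(Q(x,j))}\le cL^d\max_{|y-x|_\infty=j}\|u\|_y.\tag{2.4}$$

## 3 Localization

We now run the multiscale analysis and record its consequences.

A site $x\in\mathbb Z^d$ is *$(E,L,\gamma)$-regular* if, for all $D\in\mathcal D$, every $E$-solution $u$ for $D$ in $Q(x,L+2)$ satisfies
$$\|u\|_x\le e^{-\gamma}\max_{|y-x|_\infty\le L}\|u\|_y.$$
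Otherwise it is *singular*. This property depends only on $\omega$ in $Q(x,L+3)$. Set
$$q(L,\gamma)=\sup_{|x-y|_\infty>3L}\mathbb P[\text{for some }E\in I,\ x\text{ and }y\text{ are both }(E,L,\gamma)\text{-singular}].$$
We call $I$ a *localization interval* if there are $\mu>0$ and an integer $L_0\ge6$ such that, with $L_k=L_0^{2^k}$,
$$q(L_k,\mu L_k)\le\exp(-L_k^{1/22})\quad\text{for all }k\ge0.\tag{3.1}$$

**Proposition 3.1.** *For some $E_0>0$, $(0,E_0)$ is a localization interval.*

*Proof.* We first show that for large $L$,
$$\gamma\ge L^{1/5},\ q(L,\gamma)\le L^{-5d}\quad\Longrightarrow\quad q\big(L^2,\gamma L(1-L^{-1/20})\big)\le\exp(-L^{1/11}).\tag{3.2}$$
Put $N=\lceil L^{1/10}\rceil$ and $\varepsilon=\exp(-L^{1/10})$, and let $|x-y|_\infty>3L^2$. We exclude two events.

- For some $E\in I$, there are $2N$ sites that are $(E,L,\gamma)$-singular, have mutual distances above $3L$, and all lie within distance $L^2$ of $x$, or all within distance $L^2$ of $y$. Grouping the sites in pairs, independence bounds the probability by $2((2L^2+1)^{2d}L^{-5d})^N\le2e^{-N}$.
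- The sets $\Sigma_{x,L^2}(0)$ and $\Sigma_{y,L^2}(v')$ are within distance $2\varepsilon$. By (2.3), the probability is at most $cL^{14d}\varepsilon$.

Outside these events, let $E\in I$. It is at distance more than $\varepsilon$ from one of the two sets, say from the one attached to $x$. Call $j\le L^2$ *bad* if some site at distance $j$ from $x$ is $(E,L,\gamma)$-singular. At most $14NL$ integers are bad.

Let $u$ be an $E$-solution in $Q(x,L^2+2)$, and set $f(j)=\max_{|z-x|_\infty\le j}\|u\|_z$. If $1\le j\le L^2-L$ is not bad, then (2.4) gives
$$f(j-1)\le cL^{2d}\varepsilon^{-1}e^{-\gamma}f(j+L)\le e^{-\gamma+2L^{1/10}}f(j+L).$$
Starting from $f(0)$ and skipping the bad integers, we can apply this at least $L-16N$ times. Since $(\gamma-2L^{1/10})(L-16N)\ge\gamma L(1-L^{-1/20})$, we obtain (3.2).

To start the induction, tile space by cubes of side $r=L^{1/(d+2)}$. With probability at least $1-L^{-5d}$, each tile meeting $U=Q(x,L)$ contains a whole obstacle. On such a tile, Poincaré's inequality gives $\int g^2\le cr^{d+2}\int|\nabla g|^2$ for functions $g$ vanishing on the obstacle. So $H_U\ge c/L\ge2\kappa^2$, where $\kappa=L^{-3/4}$.

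Let $E<\kappa^2$, and take $\eta=(e^{\kappa\operatorname{dist}(\cdot,U^c)}-2)_+$ in (1.3). We get $\|\eta u\|^2\le\frac12\|(\eta+2)u\|^2_{L^2(U)}$, hence $\|\eta u\|\le5\|u\|_{L^2(U)}$. Thus $x$ is $(E,L,L^{1/5})$-regular for all $E<\kappa^2$.

Fix such a large $L$ and set $E_0=\kappa^2$. Then (3.2) can be iterated. The ratios $\gamma/L$ stay bounded below, because $\prod_k(1-L_k^{-1/20})>0$. This gives (3.1) with $L_0=L^2$. ∎

From now on $I$ is a localization interval. Set $R_k=L_k^{800d}$. Let $\mathcal G_k$ be the event that, for all $j\ge k$, all $E\in I$, and all sites $y,z\in Q(0,2R_j)$ with $|y-z|_\infty>3L_j$, one of $y,z$ is $(E,L_j,\mu L_j)$-regular. By (3.1),
$$\mathbb P[\mathcal G_k^c]\text{ decays faster than any power of }L_k,\text{ and a.s. }\mathcal G_k\text{ holds for large }k.\tag{3.3}$$

For an eigenvalue $\lambda\in I$ of $H$, let $w_\lambda(x)$ be the supremum of $\|\phi\|_x$ over its normalized eigenfunctions. Given $k$, we say that $\lambda$ is *present at $x$* if $w_\lambda(x)>e^{-\mu L_k}$. The *center* $x(\lambda)$ is the lexicographically first maximizer of $w_\lambda$. It exists by (a) below.

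**Proposition 3.2.** *Almost surely, $H$ has pure point spectrum in $I$, with finite multiplicities. For large $k$, on $\mathcal G_k$, the following holds for all sites $x\in Q(0,R_k)$.*

(a) *If $\lambda$ is present at $x$, then $w_\lambda(y)\le e^{-\mu L_j}$ whenever $j\ge k$ and $3L_j<|y-x|_\infty\le3L_{j+1}$. In particular $|x(\lambda)-x|_\infty\le3L_k$.*

(b) *An orthonormal family of eigenfunctions with eigenvalues present at $x$ has at most $cL_k^d$ members. If instead none of the eigenvalues is present at $x$, the family satisfies $\sum\|\phi\|_x^{1/2}\le1$ and $\sum\|\phi\|_x^2\le e^{-\mu L_k}$.*

(c) *If $x(\lambda)=x$, then $\lambda$ is present at $x$, and $\operatorname{dist}(\lambda,\Sigma_{x,4L_k}(v))\le e^{-\mu L_k/2}$ for all $v$.*

*Proof.* If $\lambda$ is present at $x$, then $x$ is $(\lambda,L_j,\mu L_j)$-singular for all $j\ge k$. The sites $y$ in (a) are therefore regular, which proves (a).

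Each normalized eigenfunction of such a $\lambda$ has at least half its mass in $Q(x,3L_k+1)$. So (1.2) gives the first claim in (b), and the finiteness of multiplicities. For the second claim, apply the first one at scale $j+1$ to the eigenvalues with $e^{-\mu L_{j+1}}<w_\lambda(x)\le e^{-\mu L_j}$, and sum over $j\ge k$.

For (c), let $j\ge k$ be minimal with $w_\lambda(x)>e^{-\mu L_j}$. Half the mass lies in $Q(x,3L_j+1)$, and $x$ maximizes $w_\lambda$. Hence $w_\lambda(x)\ge cL_j^{-d/2}>e^{-\mu L_{j-1}}$, so $j=k$. The last claim follows from (a) and (2.4).

It remains to show that the spectrum is pure point. On $\mathcal G_k$, let $3L_k<|y-x|_\infty\le3L_{k+1}$, and let $R$ be large. Every eigenfunction of $H_{B_R}$ with eigenvalue in $I$ satisfies
$$\|\phi\|_x\|\phi\|_y\le e^{-\mu L_k}\sum_z\|\phi\|_z^2,$$
where $z$ runs over the sites within distance $L_k$ of $x$ or $y$. By (1.2),
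$$\|1_{Q(y,1)}f(H_{B_R})1_{Q(x,1)}\|\le cL_k^de^{-\mu L_k}\quad\text{for }f\in C_c(I),\ |f|\le1.$$
By strong convergence as $R\to\infty$, the same bound holds for $H$. It then extends to Borel $f$ with $|f|\le1_I$. Thus a.s. $\sum_y\sup_t\|1_{Q(y,1)}e^{-itH}1_I(H)1_{Q(x,1)}\|<\infty$ for all $x$. Since $1_{Q(y,1)}1_I(H)$ is compact by (1.2), the RAGE theorem (Section 5.4 of [1]) concludes the proof. ∎

**Lemma 3.3.** *Almost surely, each eigenvalue $\lambda\in I$ of $H$ admits only finitely many eigenvalues $\lambda'\in I$ with*
$$|\lambda'-\lambda|\le\big(1\vee|x(\lambda')-x(\lambda)|_\infty\big)^{-12d}.\tag{3.4}$$

*Proof.* Fix $x=x(\lambda)$. By (b) and (c), a bounded set contains the centers of only finitely many eigenvalues. Suppose that (3.4) holds, with $y=x(\lambda')$ and $12L_k<|y-x|_\infty\le12L_{k+1}$ for a large $k$. By (c), $\Sigma_{x,4L_k}(0)$ and $\Sigma_{y,4L_k}(v')$ are within distance $2L_k^{-12d}$. By (2.3), this happens for some such $y$ with probability at most $cL_k^{2d+7d-12d}$. The Borel–Cantelli lemma gives the claim. ∎

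## 4 Moving one obstacle

In this section we show that each eigenvalue responds to the motion of some obstacle, and we draw two consequences.

Let $X$ be the complexification of $H^1_0(\mathcal C)$, and let $X^*$ be its dual. All pairings are bilinear. A *deformation* is a holomorphic map $s\mapsto\Phi_s-\mathrm{id}\in W^{1,\infty}(\mathbb R^d;\mathbb C^d)$, defined on a disc centered on the real axis. We require that it be real for real $s$, have norm below $\frac12$, and be supported in a fixed bounded set. We associate with it the symmetric forms
$$A_s(E)[u,v]=\int\Big(\tfrac12(D\Phi_s^T)^{-1}\nabla u\cdot(D\Phi_s^T)^{-1}\nabla v-Euv\Big)\det D\Phi_s\,dz.\tag{4.1}$$
They form a holomorphic family of operators from $X$ to $X^*$. For real $s$, composition with $\Phi_s$ identifies the eigenspace of $\Phi_s(\mathcal C)$ at energy $E$ with $\ker A_s(E)$. We can *rebase* a deformation of small norm at a real $s_0$, by passing to $\Phi_s\circ\Phi_{s_0}^{-1}$.

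**Lemma 4.1.** *Let $\omega$ be in general position, let $x_1\in\omega$, and let $b$ be a unit vector. There is a deformation with $\Phi_0=\mathrm{id}$ which, for small real $s$, maps $B(x_1,1)$ onto $B(x_1+sb,1)$ and maps every other obstacle onto itself.*

*Proof.* Let $x_2,\dots,x_N$ be the other points within distance $4$ of $x_1$. Put $x_1(s)=x_1+sb$, and $x_i(s)=x_i$ for $i\ge2$. Choose smooth $\theta_i$ with values in $[0,1]$, equal to $1$ near $\partial B(x_i,1)$, and supported in thin shells around these spheres. By general position, we can arrange that at each $z$ the vectors $z-x_i$ with $\theta_i(z)>0$ are independent.

We look for $\Phi_s(z)=z+\sum_j\alpha_j(z)\theta_j(z)(z-x_j)$, with $\alpha\in C^1(B(x_1,2);\mathbb C^N)$ solving
$$\theta_i\big[(\Phi_s(z)-x_i(s))^2-(z-x_i)^2\big]+(1-\theta_i)\alpha_i=0,\qquad1\le i\le N.$$
At $s=0$ and $\alpha=0$, the derivative in $\alpha$ is the matrix $2\theta_i\theta_j(z-x_i)\cdot(z-x_j)+(1-\theta_i)\delta_{ij}$, which is positive definite. The implicit function theorem gives a solution that is holomorphic in $s$. By local uniqueness, $\alpha(z)=0$ where $\theta_1(z)=0$. So $\Phi_s$ extends by the identity. For small real $s$ it is a diffeomorphism sending each sphere onto the required sphere. ∎

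On the sphere around $x_i$, let $\mathbf n=z-x_i$. On an eigenspace of $H_{\mathcal C}$, define the *force* on $x_i$ in the direction $b$ by
$$F_{x_i,b}[\phi,\psi]=\tfrac12\int_{\partial B(x_i,1)\cap\partial\mathcal C}\partial_{\mathbf n}\phi\,\partial_{\mathbf n}\psi\;b\cdot\mathbf n\,d\sigma.$$

**Lemma 4.2.** *If $\Phi_0=\mathrm{id}$, $Y=\partial_s\Phi_s|_{s=0}$ and $\phi,\psi\in\ker A_0(E)$, then*
$$\partial_sA_s(E)|_{s=0}[\phi,\psi]=\tfrac12\int_{\partial\mathcal C}\partial_{\mathbf n}\phi\,\partial_{\mathbf n}\psi\;Y\cdot\mathbf n\,d\sigma.\tag{4.2}$$
*Moreover, a.s., for each eigenvalue of $H_{\mathcal C}$ in $I$ there are $x_i\in\omega$ and a coordinate direction $b$ such that $F_{x_i,b}\ne0$ on the eigenspace.*

*Proof.* Formula (4.2) is Hadamard's. Its left side equals $\int\sum_{i,j}\mathcal T_{ij}\partial_iY_j$, where
$$\mathcal T_{ij}=\big(\tfrac12\nabla\phi\cdot\nabla\psi-E\phi\psi\big)\delta_{ij}-\tfrac12\big(\partial_i\phi\,\partial_j\psi+\partial_j\phi\,\partial_i\psi\big).$$
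This tensor is divergence free in $\mathcal C$. Every boundary point has an exterior unit ball. The usual barrier and interior estimates therefore give $|\phi(z)|+|\nabla\phi(z)|\le c\|\phi\|_{L^2(B(z,2))}$, so $\mathcal T$ is locally bounded.

The eigenfunctions are smooth up to the boundary, away from the pairwise intersections of the spheres. These intersections have codimension at least two, so they can be removed by cutoffs whose gradients tend to $0$ in $L^1_{\rm loc}$. The divergence theorem now yields (4.2).

Let $\phi$ be real and normalized, with eigenvalue $E\in I$. By Proposition 3.2(a), it decays faster than any power, while a.s. the number of obstacles in $B(0,R)$ grows polynomially. So the same computation applies to $Y(z)=z$. The integral of the trace of $\mathcal T$ is $(d-2)E-dE$, and on the sphere around $x_i$ we have $z\cdot\mathbf n=x_i\cdot\mathbf n+1$. Hence
$$-2E=\sum_i\sum_b(x_i\cdot b)\,F_{x_i,b}[\phi,\phi]+\tfrac12\int_{\partial\mathcal C}|\partial_{\mathbf n}\phi|^2d\sigma,$$
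where $b$ runs over the coordinate directions. The left side is negative, so some force is non-zero. ∎

Now fix a configuration $\omega'$, a coordinate direction $b$ and $y\in b^\perp$. Set $\omega(s)=\omega'+\delta_{y+sb}$, and write $F$ for the force on $y+sb$ in the direction $b$. Call $s$ *generic* if $\omega(s)$ is in general position. Generic values form an open set.

**Lemma 4.3.** (i) *For all but countably many generic $s$, $F$ is a multiple of the scalar product on every eigenspace of $H_{\mathcal C}$.*

(ii) *Let $\mathcal N\subset\mathbb R$. Consider the generic $s$ for which $H_{\mathcal C}$ has an eigenvalue in $\mathcal N$ with $F\neq0$ on its eigenspace. They form a null set if $\mathcal N$ is null, and a countable set if $\mathcal N$ is countable.*

*Proof.* It suffices to work on an interval carrying a deformation from Lemma 4.1. By (4.2) and rebasing, $\partial_sA_s(E)$ represents $F$ on $\ker A_s(E)$. Write $\langle u,v\rangle_s=\int uv\det D\Phi_s$. If $A_s(E)u=0$ and $A_{s'}(E')u'=0$, then by symmetry
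$$(E-E')\langle u,u'\rangle_{s'}=(s-s')\big(\partial_sA_s(E)[u,u']+O(|s-s'|)\big).\tag{4.3}$$

(i) Consider the set of $(s,E,u,v)$ with $u,v$ real and orthonormal in $\ker A_s(E)$, and $F[u,v]\ne0$. It is a separable metric space. Suppose that $(s_k,E_k,u_k,v_k)\to(s,E,u,v)$ in this space, with $s_k\neq s$. Applied to $u,u_k$, (4.3) gives $E-E_k=O(|s-s_k|)$. Applied to $u,v_k$, it then gives $F[u,v]=0$, a contradiction. So $s$ is locally constant on this space, and takes countably many values.

(ii) Consider the set of $(s,E,u)$ with $u$ real, $A_s(E)u=0$ and $F[u,u]\ne0$. By (4.3), each of its points has a neighborhood on which $s$ is a Lipschitz function of $E$. Countably many such neighborhoods cover the set. ∎

## 5 Twins and simplicity of the spectrum

The purpose of this section is to prove the following result.

**Theorem 5.1.** *Let $I$ be a localization interval. Almost surely, all eigenvalues of $H_{\mathcal C}$ in $I$ are simple. The measure $m$ is absolutely continuous on $I$.*

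Let $t_0$ be a small constant. A *twin* $(x,t,e)$ is a pair of points $x\pm te$ of $\omega$, with $0<t<t_0$ and $|e|=1$, such that $B(x,4)$ contains no other point of $\omega$ and $\partial B(x,2)\subset\mathcal C$. To *merge* the twin is to replace the pair by the single point $x$.

The union of the two balls is star-shaped about $x$, with radial function
$$\rho_t(z)=t\,|e\cdot z|+\sqrt{1-t^2+t^2(e\cdot z)^2},\qquad z\in S^{d-1}.$$
The key point is that $\rho_t$ is holomorphic in $t$ near $0$, with values in the Lipschitz functions on the sphere. Fix a smooth $\chi$ supported in $(\frac12,2)$ with $\chi(1)=1$, and set
$$\Psi_t(x+rz)=x+\big(r+\chi(r)(\rho_t(z)-1)\big)z.\tag{5.1}$$
For $|t|<2t_0$ this is a deformation, supported in $B(x,2)$, whose derivative in $t$ has norm at most $c$. For $t>0$ it maps $B(x,1)$ onto the union of the two balls. By (4.2), the derivative at $t=0$ of the associated forms, on an eigenspace of the merged configuration, is
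$$C_e[\phi,\psi]=\tfrac12\int_{S^{d-1}}|e\cdot z|\,\partial_{\mathbf n}\phi(x+z)\,\partial_{\mathbf n}\psi(x+z)\,d\sigma(z).\tag{5.2}$$
This form is positive definite on real eigenfunctions. Indeed, an eigenfunction with vanishing Cauchy data on the sphere vanishes on the connected set $\mathcal C$.

We first need twins whose merging is a small perturbation at a given energy. We call $E$ *tame* for $\omega$ if the following two conditions hold.

- **(T1)** The operator $A=H_{\mathcal C}-E:X\to X^*$ is injective, and its range contains all $f\in X^*$ of bounded support. We write $Gf=A^{-1}f$. By the closed graph theorem, $G$ is bounded on the functionals supported in a given ball. Let $g(x)$ be its norm for the ball $B(x,2)$.
- **(T2)** For each $\delta>0$, there are infinitely many twins $(x,t,e)$ with $t\,g(x)<\delta$.

**Lemma 5.2.** *Almost surely, almost every $E\in I$ is tame.*

*Proof.* Condition (T1) is a form of the Simon–Wolff condition [17]. Let $\phi$ run over an orthonormal eigenbasis for $H_{\mathcal C}$ in $I$, with eigenvalues $\lambda_\phi$. By Proposition 3.2(b), $\sum_\phi\|\phi\|_x^{1/2}<\infty$ for all $x$. So $\sum_\phi(\|\phi\|_x/|\lambda_\phi-E|)^{1/2}$ is integrable over $E\in I$. Hence, for a.e. $E$,
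$$\sum_\phi\frac{\|\phi\|_x}{|\lambda_\phi-E|}<\infty\quad\text{for all }x.$$
If $f$ has bounded support, (1.3) bounds $|\langle f,\phi\rangle|$ by a constant times a finite sum of terms $\|\phi\|_x$. The series $\sum_\phi\langle f,\phi\rangle\phi/(\lambda_\phi-E)$ thus converges in $X$. On the spectral subspace of $I^c$, $A$ is invertible. This proves (T1).

Now fix an $E$ for which (T1) holds a.s. By the Mecke formula, (T1) also holds a.s. for $\omega+\delta_x$, for a.e. $x$. With positive probability, $\omega$ has no point in $B(x,4)$ and $x\in\mathcal C$. On this event, compare $\omega+\delta_x$ with $\omega+\delta_{x+te}+\delta_{x-te}$ by means of (5.1). The operator $A$ changes by a term of norm at most $ct$, whose values are supported in $B(x,2)$. For small $t$, a Neumann series shows that $g(x)$ for the second configuration is at most $c$ times $g(x)$ for the first.

By the Mecke formula for pairs, the twins with $t\,g(x)<\delta$ therefore have positive intensity. Ergodicity gives (T2) a.s., and Fubini's theorem concludes the proof. ∎

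Next, fix a configuration $\omega''$, a line $\{y+sb\}$ as in Section 4, a point $x$ and an energy $E$. Let $\kappa(s,t,e)$ be the multiplicity of $E$ for $H_{\mathcal C}$ in the configuration
$$\omega''+\delta_{y+sb}+\delta_{x+te}+\delta_{x-te}.$$
We call $(t,e)$ *exceptional* if one of the following holds.

- **(E1)** For some $s$ and some integer $p$, $(s,t)$ is an isolated point of $\{(s',t'):\kappa(s',t',e)\ge p\}$.
- **(E2)** For some $s_1$, the configuration $\omega''+\delta_{y+s_1b}+\delta_x$ is in general position, has no point other than $x$ in $B(x,4)$, and has $E$ as a multiple eigenvalue of $H_{\mathcal C}$. Moreover, on that eigenspace $C_e$ is positive definite and is a multiple of $F$.

**Lemma 5.3.** *The exceptional $(t,e)$ form a null set.*

*Proof.* For each $e$, only countably many $t$ satisfy (E1).

In (E2), $F$ is definite. By Lemma 4.3(ii) with $\mathcal N=\{E\}$, the value $s_1$ lies in a countable set that does not depend on $e$. Fix such an $s_1$. Choose real eigenfunctions $\phi_1,\phi_2$ that are orthonormal for $F$ or $-F$, and set $\phi=\phi_1+i\phi_2$. Then $F[\phi,\phi]=0$.

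The function $h(z)=\partial_{\mathbf n}\phi(x+z)$ is real analytic on $S^{d-1}$. If (E2) holds for $e$ and $s_1$, then $h\not\equiv0$ and
$$\int_{S^{d-1}}|e\cdot z|\,h(z)^2\,d\sigma(z)=0.\tag{5.3}$$
Write $e=Re_1$ with $R\in SO(d)$, and change variables. The integral is then seen to be real analytic in $R$. So if (5.3) holds on a set of positive measure, it holds for all $e$.

By the Funk–Hecke formula, the kernel $|e\cdot z|$ multiplies each even spherical harmonic by a non-zero constant (injectivity of the cosine transform). Hence the even part of $h^2$ vanishes, that is,
$$\big(h(-z)-ih(z)\big)\big(h(-z)+ih(z)\big)=0\quad\text{on }S^{d-1}.$$
The sphere is connected and $h$ is analytic, so one of the two factors vanishes identically. Applying the relation $h(-z)=\pm ih(z)$ twice gives $h=-h$. This contradicts $h\not\equiv0$. ∎

*Proof of Theorem 5.1.* By Lemmas 4.2 and 4.3(ii) and the Mecke formula, a.s. no eigenvalue of $H_{\mathcal C}$ in $I$ lies in a given null set. Since the spectrum in $I$ is pure point, $m$ is absolutely continuous on $I$.

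We turn to simplicity. By Lemma 4.2 and the Mecke formula, it suffices to prove the following for each coordinate direction $b$:
$$\begin{gathered}\text{for a.e. }(\omega',y,s),\text{ in the configuration }\omega(s)=\omega'+\delta_{y+sb},\\ \text{each eigenvalue in }I\text{ with }F\ne0\text{ is simple.}\end{gathered}\tag{5.4}$$

*Step 1: a null set of energies.* Let $\mathcal N_1(\omega',y)$ be the set of $E$ for which some pair $x\pm te$ of points of $\omega'$ is exceptional, with $\omega''$ the rest of $\omega'$. By Lemma 5.3, the Mecke formula for pairs and Fubini's theorem, $\mathcal N_1$ is null for a.e. $(\omega',y)$. Also, for a.e. $(\omega',y)$ and a.e. $s_0$, the value $s_0$ is generic, $\mathcal C$ is connected in $\omega(s_0)$, and a.e. $E\in I$ is tame for $\omega(s_0)$.

Fix such a pair $(\omega',y)$. Cover the generic values of $s$ by countably many open intervals of generic values, each carrying a deformation from Lemma 4.1. We take the intervals so short that these deformations have norm below a small constant, specified in Step 2. Fix one interval, choose $s_0$ in it as above, and rebase the deformation at $s_0$.

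Let $\mathcal N$ be the union of $\mathcal N_1$ and the energies in $I$ that are not tame for $\omega(s_0)$. This null set does not depend on $s$. By Lemma 4.3, for a.e. $s_*$ in the interval, every eigenvalue $E\in I$ of $\omega(s_*)$ with $F\neq0$ satisfies
$$E\notin\mathcal N,\quad\text{and }F\text{ is a non-zero multiple }f_*\text{ of the scalar product.}\tag{5.5}$$
We assume that such an $E$ has multiplicity $p\ge2$, and derive a contradiction.

*Step 2: reduction to a matrix.* Let $X$, $A$, $G$ refer to $\omega(s_0)$, and put $V_s=A_s(E)-A$. The values of $V_s$ are supported in a fixed ball. The operator $T=1+GV_{s_*}$ on $X$ has the same kernel as $A_{s_*}(E)$.

We claim that $T$ is Fredholm of index $0$. Let $\theta$ be a cutoff equal to $1$ near that ball, with $|\theta|,|\nabla\theta|\le1$, and let $\mathcal R=(H_{\mathcal C}+1)^{-1}$. For $f$ supported in the ball, $A(\theta\mathcal Rf)=f+Pf$, where $P$ is bounded into $L^2(\operatorname{supp}\theta)$, hence compact into $X^*$. Thus
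$$T=1+\theta\mathcal RV_{s_*}-GPV_{s_*}.$$
The last term is compact. We choose the small constant in Step 1 so that the middle term has norm less than $1$. The claim follows.

Let $\phi_1,\dots,\phi_p$ be a real basis of $\ker T$, orthonormal for $\langle\cdot,\cdot\rangle_{s_*}$. We have $\langle A\phi_k,Tu\rangle=A_{s_*}(E)[\phi_k,u]=0$ for all $u$. So the $p$ independent functionals $A\phi_k$ span the annihilator of the range of $T$.

We apply the Lyapunov–Schmidt reduction, with real complements of the kernel and of the range. For operators $S$ of small norm, it gives independent vectors $u_l(S)=\phi_l+O(\|S\|)$, holomorphic in $S$, such that
$$\ker(T+S)=\Big\{\sum_l\xi_lu_l(S):\ \Gamma(S)\xi=0\Big\},\qquad\Gamma(S)_{kl}=\langle A\phi_k,Su_l(S)\rangle.\tag{5.6}$$
The matrix $\Gamma(S)$ is real when $S$ is real. The admissible size of $S$ and the implied constants depend only on $T$, $A$ and the chosen bases and complements. In particular, they are fixed before the twin is chosen.

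*Step 3: continuation to the merged configuration.* Let $(x,t_*,e)$ be a twin of $\omega(s_0)$, far from the moving obstacle. Rebase (5.1) at $t_*$, and let $W_t$ be the resulting change in the form. The two deformations have disjoint supports. So the configuration with parameters $(s,t)$ corresponds to $A+V_s+W_t$, whose kernel is that of $T+S(s,t)$, where
$$S(s,t)=G(V_s-V_{s_*})+GW_t.$$
For complex $t$ with $|t|<2t_*$, we have $\|GW_t\|\le c\,t_*g(x)$. Write $\Gamma(s,t)=\Gamma(S(s,t))$. By (5.5) and (5.6),
$$\Gamma(s,t)=f_*(s-s_*)\,\mathrm{Id}+O\big(|s-s_*|^2+t_*g(x)\big).\tag{5.7}$$

Choose a small $\sigma>0$. Then, by (T2), choose the twin so that $t_*g(x)$ is much smaller than $\sigma$. By Rouché's theorem, for each $|t|<2t_*$ the trace of $\Gamma(\cdot,t)$ has exactly one zero $\bar s(t)$ in the disc $|s-s_*|<\sigma$. The function $\bar s$ is holomorphic, and real for real $t$.

For real $(s,t)$ near $(s_*,t_*)$, we have $\kappa(s,t,e)\ge p$ exactly when $\Gamma(s,t)=0$, and this forces $s=\bar s(t)$. Since $E\notin\mathcal N_1$, (E1) fails, so $(s_*,t_*)$ is not isolated among these points. The zeros of the holomorphic function $t\mapsto\Gamma(\bar s(t),t)$ thus accumulate at $t_*$. Hence
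$$\Gamma(\bar s(t),t)=0\quad\text{for all }|t|<2t_*.\tag{5.8}$$

*Step 4: the contradiction.* By (5.6) and (5.8), the vectors $u_l(t)=u_l(S(\bar s(t),t))$ form a holomorphic basis of $\ker(A+V_{\bar s(t)}+W_t)$. Differentiate the equation $(A+V_{\bar s(t)}+W_t)u_l(t)=0$ at $t=0$, and pair with $u_k(0)$. By symmetry, the term containing $u_l'(0)$ drops out. We obtain
$$\bar s'(0)\,F+C_e=0$$
on the $p$-dimensional eigenspace of the merged configuration with $s_1=\bar s(0)$. There $C_e$ is positive definite, as noted below (5.2). So (E2) holds, and $E\in\mathcal N_1$. This contradicts (5.5), and proves (5.4). ∎

## 6 Poisson statistics and the law of the gaps

We now deduce the limit theorems from simplicity.

**Theorem 6.1.** *Let $I$ be a localization interval. For a.e. $E\in I$, the convergence (0.3) holds. In addition, the points*
$$\big(|B_\ell|(\lambda-E),\,x(\lambda)/\ell\big),$$
*where $\lambda$ runs over the eigenvalues of $H_{\mathcal C}$ in $I$ with $x(\lambda)\in B_\ell$, converge in law to a Poisson process on $\mathbb R\times(-1,1)^d$ of intensity $2^{-d}n(E)$.*

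We begin by selecting the energies. For an eigenvalue $\lambda\in I$ of $H$, let $r(\lambda)$ be the supremum of the following numbers:

- the diameters of the cavities that have $\lambda$ as an eigenvalue;
- the $r\ge1$ for which some eigenvalue $\lambda'\ne\lambda$ in $I$ has $|x(\lambda')-x(\lambda)|_\infty\le r$ and $|\lambda'-\lambda|\le r^{-12d}$.

By finite multiplicity and Lemma 3.3, a.s. $r(\lambda)<\infty$ for all $\lambda$. For integer $R$ and $A\subseteq I$, set
$$m_R(A)=\mathbb E\,\#\{\lambda\in A:\ x(\lambda)=0,\ r(\lambda)\ge R\}.$$
By translation invariance, the expected number of eigenvalues in $I$ with center $0$ is at most $\mathbb E\operatorname{tr}(1_{[0,1)^d}1_I(H))$, which is finite. So $m_R(I)\downarrow0$. The Lebesgue derivatives of the measures $m_R$ therefore decrease to $0$ almost everywhere. Hence, for a.e. $E\in I$,
$$m\text{ has derivative }n(E)\text{ at }E,\qquad\lim_{R\to\infty}\ \limsup_{\varepsilon\to0}\ \varepsilon^{-1}m_R([E-\varepsilon,E+\varepsilon])=0.\tag{6.1}$$
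Fix such an $E$ and a bounded interval $J$. Put $J_\ell=E+J/|B_\ell|$.

For a cube $D$, let $N_D^*$ be the number of eigenvalues in $J_\ell$ of $D_\omega$ with the cavities contained in $D$ removed. It depends only on the points within distance $1$ of $D$. Let $Z_D^*$ be the number of eigenvalues of $H_{\mathcal C}$ in $J_\ell$ with center in $D$. By translation invariance,
$$\mathbb E Z_D^*=\#(D\cap\mathbb Z^d)\;m(J_\ell).\tag{6.2}$$
Set $\ell'=\lfloor\ell^{1/20}\rfloor$.

**Lemma 6.2.** *Uniformly over open cubes $D\subseteq B_\ell$ with integer corners and side at least $\ell'$,*
$$\mathbb P[N_D^*\ne Z_D^*]=o(|D|/\ell^d).$$

*Proof.* Choose $k$ such that $L=L_k$ satisfies $\ell^{1/(400d)}<L\le\ell^{1/(200d)}$. Then $R_k\ge\ell^2$. Put $\eta=e^{-\mu L/10}$, and let $W=[E-\tau\ell^{-d},E+\tau\ell^{-d}]$, with a constant $\tau$ so large that $W$ contains the $\eta$-neighborhood of $J_\ell$. We exclude four events.

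1. The event $\mathcal G_k^c$.
2. Some site $x$ within distance $10L$ of $\partial D$ has $\operatorname{dist}(E,\Sigma_{x,4L}(v))\le2\tau\ell^{-d}$, with $v$ from (2.2).
3. Some eigenvalue of $H$ with center in $D$ is within $\eta$ of an endpoint of $J_\ell$.
4. Some eigenvalue $\lambda\in W$ of $H$ with center in $D$ has $r(\lambda)\ge L$.

Each has probability $o(|D|/\ell^d)$. For the first, use (3.3). For the second, (2.2) gives the bound $c|D|(L/\ell')L^{4d}\ell^{-d}$. For the third, use Proposition 3.2(c) and (2.2). For the fourth, use (6.1).

Outside these events, Proposition 3.2(c) shows that no eigenvalue of $H$ in $W$ has its center within $10L$ of $\partial D$.

Let $\psi$ be a normalized eigenfunction of $H_D$ with eigenvalue $\lambda\in J_\ell$, and let $x$ maximize $\|\psi\|_x$. In any cube of radius $5L$, $D$ coincides with a member of $\mathcal D$. Since $\|\psi\|_x\ge c\ell^{-d/2}$, the site $x$ is singular. So $\|\psi\|_y\le e^{-\mu L}$ whenever $|y-x|_\infty>3L$. By (2.4) and the exclusion of event 2, $x$ is at distance more than $10L$ from $\partial D$.

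By (1.4), $\tilde\psi=\theta_{x,4L}\psi$ then satisfies
$$\|\tilde\psi-\psi\|\le\eta^3,\qquad\|(H-\lambda)\tilde\psi\|\le\eta^3.$$
Eigenvalues of $H$ in $I$ with center outside $D$ are not present at any site within $4L+1$ of $x$. By Proposition 3.2(b), the projection of $\tilde\psi$ on their eigenspaces has norm at most $\eta^3$. Thus $\psi$ lies within $\eta$ of the span of the eigenfunctions of $H$ that have center in $D$ and eigenvalue within $\eta$ of $\lambda$.

Conversely, take a normalized eigenfunction of $H$ with eigenvalue $\lambda\in J_\ell$ and center $x\in D$, and multiply it by $\theta_{x,4L}$. We see in the same way that it lies within $\eta$ of the span of the eigenfunctions of $H_D$ with eigenvalue within $\eta$ of $\lambda$.

If $N$ orthonormal vectors lie within $\eta$ of a subspace and $N\eta^2<1$, that subspace has dimension at least $N$. Here $N$ is at most a power of $\ell$. Since event 3 is excluded, we conclude that, with multiplicities,
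$$\#\{\text{eigenvalues of }H_D\text{ in }J_\ell\}=\#\{\text{eigenvalues of }H\text{ in }J_\ell\text{ with center in }D\}.\tag{6.3}$$

It remains to remove the cavities. If a cavity contained in $D$ has an eigenvalue $\lambda\in J_\ell$, then $\lambda$ is present at a site within distance $1$ of $D$. So $x(\lambda)$ is within $3L+1$ of $D$, and therefore lies in $D$. Conversely, suppose that a cavity has an eigenvalue $\lambda\in J_\ell$ with $x(\lambda)\in D$. The cavity meets $Q(x(\lambda),3L+1)$ and has diameter less than $L$, so it is contained in $D$. The cavities thus contribute equally to both sides of (6.3), and $N_D^*=Z_D^*$. ∎

*Proof of Theorem 6.1.* Place in $B_\ell$ a grid of cubes $Q$ of side $\ell'$ with integer corners, separated by corridors of width $3$, and covering a fraction $1-o(1)$ of the volume. The variables $N_Q^*$ are i.i.d. By (6.1), (6.2) and Lemma 6.2, with probability tending to $1$,
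$$N^*_{B_\ell}=Z^*_{B_\ell}=\sum_QZ_Q^*,\qquad\text{and }Z^*_Q=N^*_Q\text{ for all }Q.\tag{6.4}$$

Suppose that $Z^*_Q\ge2$. By Theorem 5.1, the eigenvalues counted are *distinct*. They differ by at most $c\ell^{-d}\le\ell'^{-12d}$, so each of them has $r(\lambda)\ge\ell'$. Hence, by (6.1),
$$\sum_Q\mathbb E\big[Z_Q^*;\ Z_Q^*\ge2\big]\le c\,\ell^d\,m_{\ell'}(J_\ell)\longrightarrow0.\tag{6.5}$$
With (6.2) and Lemma 6.2, this gives
$$\sum_Q\mathbb P[N_Q^*=1]\longrightarrow n(E)|J|,\qquad\sum_Q\mathbb P[N_Q^*\ge2]\longrightarrow0.$$

Apply this to finitely many disjoint intervals, and to one interval containing them all. The Poisson limit theorem for independent rare events shows that the counts converge to independent Poisson variables with the required means. This is (0.3). The statement about centers follows in the same way, by grouping the cubes $Q$ according to their position, since $\ell'/\ell\to0$. ∎

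**Corollary 6.3.** *The convergence (0.4) holds in every localization interval.*

*Proof.* Let $\gamma_\ell(u)$ be the Lebesgue measure of the set of $E\in J$ for which $(E,E+u/|B_\ell|]$ contains no $\lambda_i^*$. Define $\tilde\gamma_\ell(u)$ in the same way from the eigenvalues of all the cubes $Q$, with their cavities removed. By (6.4), Theorem 6.1 and dominated convergence,
$$\mathbb E|\gamma_\ell(u)-\tilde\gamma_\ell(u)|\to0,\qquad\mathbb E\gamma_\ell(u)\to\gamma(u)=\int_Je^{-un(E)}dE.$$
By (1.1), resampling one cube changes $\tilde\gamma_\ell(u)$ by at most $cu(\ell'/\ell)^d$. The Efron–Stein inequality then bounds its variance by $cu^2(\ell'/\ell)^d$. So $\gamma_\ell(u)\to\gamma(u)$ in probability.

Let $\Delta_\ell(u)$ be the number of gaps counted in (0.4). For $h>0$,
$$\Delta_\ell(u+h)\le\frac{|B_\ell|}h\big(\gamma_\ell(u)-\gamma_\ell(u+h)\big)\le\Delta_\ell(u)+2.$$
Letting $\ell\to\infty$ and then $h\to0$, we find that $\Delta_\ell(u)/|B_\ell|\to-\gamma'(u)$ in probability. This is (0.4). ∎

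**Remark 6.4.** 1) A cavity need not contain a twin, so Section 5 says nothing about cavities. By (6.3), the only obstruction to (0.3) for the full domain $B_\ell\cap O_\omega$ would be multiple eigenvalues of $H$ that involve cavities. We leave open whether these occur.

2) The proof of Theorem 5.1 uses that two coincident hard obstacles act as a single one, and that the merging (5.1) is analytic. Both facts fail for soft obstacles. The analogue of (0.3) for bounded Poisson potentials is not established here.
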